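\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\hel}{\mathfrak H}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the exact order of the Hellinger risk of the nonparametric maximum likelihood estimator at every Gaussian location mixture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
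\maketitle

\begin{abstract}
We determine the squared Hellinger risk of the unconstrained nonparametric maximum likelihood estimator (NPMLE) at every Gaussian location mixture on $\R^d$ and every sample size $n$, up to constants depending only on $d$. If $f^*$ is the true density and $\M_k$ is the class of $k$-component mixtures, then $n$ times the risk is comparable to
\[
\int\min(1,nf^*)+\min_{k\ge1}\big\{k+n\,\hel^2(f^*,\M_k)\big\}.
\]
There is no support, tail or separation condition, and the observations need not be identically distributed. The result improves the general risk bound of Saha and Guntuboyina by at least a factor $\log n$. It also shows that the maximal risk over $\M_k$ has order $(k/n)\log^{d/2}(en/k)$ for all $k\le n$, which identifies the power of the logarithm that they left open.
\end{abstract}

\section{Introduction}

This paper is about the accuracy of the nonparametric maximum likelihood estimator for Gaussian location mixtures in $d\geq1$ dimensions. For a probability measure $G$ on $\R^d$, write
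\[
f_G(x):=\int\phi_d(x-\theta)\,dG(\theta),
\]
where $\phi_d$ is the $N(0,I_d)$ density. Let $\M$ be the set of all such densities, and let $\M_k$ consist of those for which $G$ has at most $k$ support points. Given data $X_1,\dots,X_n$, an NPMLE is a measurable choice of
\[
\hat f_n\in\mathop{\rm argmax}_{g\in\M}\ \sum_{i=1}^n\log g(X_i).
\]
The estimator goes back to Kiefer and Wolfowitz \cite{KW}; see Lindsay \cite{L} for its existence and basic properties. Unlike maximum likelihood over $\M_k$, it solves a convex problem and needs no choice of $k$. We measure its error by $\hel^2(g,g'):=\int(\sqrt g-\sqrt{g'})^2$.

Our objective is the order of the risk at each individual mixture. We show that it is the sum of two terms. One is the best trade-off between approximation error and number of components, that is, the benchmark at which penalized choices of $k$ aim (see \cite{MM}). The other is $1/n$ times the volume of the region in which observations are expected. Both terms are needed, and nothing else is.

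Let us describe the earlier work. For $d=1$, nearly parametric rates were proved by Ghosal and van der Vaart \cite{GV} and Zhang \cite{Z}. Saha and Guntuboyina \cite{SG} gave a bound for all $d$ that involves an arbitrary compact set, and this is our starting point. Their bound is $(\log n)^{d+1}/n$ for sub-Gaussian $G$ and $k(\log n)^{d+1}/n$ on $\M_k$, and they left the correct power of $\log n$ on $\M_k$ open. On sub-Gaussian classes the minimax lower bound is $(\log n)^d/n$ (Kim and Guntuboyina \cite{KG}). The NPMLE has recently been shown to attain it, by Hundrieser and Manole \cite{HM} for $d=1$ and by Wang and Li \cite{WL} for all $d$. For $d=1$ and compactly supported $G$, Chen and Wu \cite{CW} proved that the minimax rate is $\log n/(n\log\log n)$. These sharp results concern the maximal risk over a class.

At individual mixtures less is known. Zhang and Volgushev \cite{ZV} proved that $\hel^2=O_P(1/n)$ at a fixed finite mixture when the likelihood is maximized over mixing measures on a known bounded set. For the unconstrained problem with $d=1$, Jiang and Zhang \cite{JZ} found that the likelihood ratio statistic at a single Gaussian grows at least like $\sqrt{\log n}$. We are not aware of an earlier two-sided bound for the risk of the unconstrained NPMLE that holds at every mixture.

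The proofs in \cite{Z,SG,HM,WL} rest on polynomial approximation, whose complexity does not decrease when the true mixing measure is simple. Our main new tool is an expansion of all mixtures around the true one, whose complexity is governed by the two terms above. It exploits the nonnegativity of mixing measures through an inequality for log-concave weights (Lemma \ref{square}). The expansion is combined with a change of measure argument for the upper bound, and with convex geometry for the lower bound.

Section \ref{sec:main} states the results and Section \ref{sec:ideas} explains the ideas behind them. The results are proved in Appendix \ref{app:main}. The expansion is established in Appendix \ref{app:exp}, and Appendix \ref{app:aux} contains auxiliary lemmas.

\section{Hellinger Accuracy of NPMLE}\label{sec:main}

As in \cite{Z,SG}, the observations $X_1,\dots,X_n$ are independent, $X_i$ has density $f_{G_i}$, and $\bar G_n:=(G_1+\dots+G_n)/n$. This covers both i.i.d.\ sampling and the compound setting $X_i\sim N(\theta_i,I_d)$. For a probability measure $G$, define
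\[
V_n(G):=\int_{\R^d}\min\{1,nf_G(x)\}\,dx,\qquad
K_n(G):=\min_{k\ge1}\Big\{k+n\inf_{g\in\M_k}\hel^2(g,f_G)\Big\},
\]
and $D_n(G):=V_n(G)+K_n(G)$.

\begin{theorem}\label{main}
There are positive constants $c_d,C_d$, depending only on $d$, such that for every $n\geq1$, all $G_1,\dots,G_n$ and every NPMLE,
\begin{equation}\label{main.eq}
c_d\,\frac{D_n(\bar G_n)}{n}\ \le\ \E\,\hel^2(\hat f_n,f_{\bar G_n})\ \le\ C_d\,\frac{D_n(\bar G_n)}{n}.
\end{equation}
Moreover, for each $t>0$, with probability at least $1-e^{-t}$ every $\tilde f\in\M$ satisfies
\begin{equation}\label{main.tail}
n\,\hel^2(\tilde f,f_{\bar G_n})\le C_d\Big\{D_n(\bar G_n)+t+\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{\tilde f(X_i)}\Big\}.
\end{equation}
\end{theorem}

By \eqref{main.eq}, any valid upper bound on the risk of the NPMLE is at least a constant multiple of $D_n/n$. Also, the order of the risk depends on $G_1,\dots,G_n$ only through their average.

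\begin{remark}\rm
Inequality \eqref{main.tail} covers approximate maximizers of the likelihood. Theorem 2.1 of \cite{SG} covers the larger class of estimators whose likelihood is nearly as large as that of the truth, and for that class no bound in terms of $D_n$ is possible. Indeed, for i.i.d.\ data with $G=(1-n^{-1})\delta_0+n^{-1}N(0,R^2I_d)$ and $n\ge2$, we have $D_n(G)\le C_d(\log n)^{d/2}$ for all $R$. For $R$ large, with probability at least $1/2$, every mixing measure with mass $1/(2n)$ at each observation beats the truth, wherever its remaining mass is placed.
\end{remark}

We first compare with \cite{SG}. For a nonempty compact $S\subset\R^d$, let $S^a:=\{x:\dist(x,S)\le a\}$ and $\mu_p^p:=\int\dist(\theta,S)^p\,d\bar G_n(\theta)$. Theorem 2.1 of \cite{SG} bounds the risk by $C_d\epsilon_n^2$ for every $M\ge\sqrt{10\log n}$, where
\[
\epsilon_n^2:=\vol(S^1)\frac{M^d}{n}(\log n)^{d/2+1}+(\log n)\inf_{p\ge(d+1)/(2\log n)}\Big(\frac{2\mu_p}{M}\Big)^p .
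\]

\begin{corollary}\label{corS}
For $n\ge2$ and every nonempty compact $S$,
\begin{equation}\label{corS.eq}
\E\,\hel^2(\hat f_n,f_{\bar G_n})\le C_d\Big\{\frac{(\log n)^{d/2}}{n}\vol\big(S^{\sqrt{\log n}}\big)+\bar G_n(S^c)\Big\}.
\end{equation}
Consequently the risk is at most $C_d\,\epsilon_n^2/\log n$ for all $S$ and all $M\ge\sqrt{10\log n}$.
\end{corollary}

For sub-Gaussian $\bar G_n$, a ball $S$ with radius of order $\sqrt{\log n}$ gives the rate $(\log n)^d/n$ of \cite{HM,WL}. The gain is larger when the mixing measure has more structure. In the next two results the data are i.i.d.\ with density $f_G$, and $\asymp$ denotes two-sided inequalities up to constants.

\begin{corollary}[Discrete mixing measures]\label{cork}
With constants depending only on $d$, for all $1\le k\le n$,
\[
\sup_{f_G\in\M_k}\E\,\hel^2(\hat f_n,f_G)\asymp\frac kn\Big(\log\frac{en}{k}\Big)^{d/2}.
\]
Moreover, $\E\,\hel^2(\hat f_n,f_G)\ge c_d(\log en)^{d/2}/n$ for every $G$.
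\end{corollary}

Thus the correct exponent on $\M_k$ is $d/2$, in place of $d+1$. In contrast with the constrained estimator of \cite{ZV}, the unconstrained NPMLE never has risk of order $1/n$.

\begin{corollary}[Supports of lower dimension]\label{cors}
Let $S\subset\R^d$ be a nonempty compact semialgebraic set of dimension $s$. With constants depending only on $S$, for all $n\ge3$,
\[
\sup_{G:\,G(S)=1}\E\,\hel^2(\hat f_n,f_G)\asymp\frac1n\Big\{(\log n)^{d/2}+\Big(\frac{\log n}{\log\log n}\Big)^{s}\Big\}.
\]
\end{corollary}

The dominant term changes once $s$ exceeds $d/2$. For circles or polygonal curves in the plane, such as the supports used in the simulations of \cite{SG}, the rate is exactly $(\log n)/n$. The bounds of \cite{SG} and \cite{WL} give $(\log n)^3/n$ and $(\log n)^2/n$ there. We do not optimize the dependence on $d$, and we do not treat the denoising problem of \cite{SG}.

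\section{Proof Ideas}\label{sec:ideas}

From now on $c$ and $C$ are positive constants that depend only on $d$ and may change between occurrences. Any further dependence is shown by a subscript. The Euclidean norm is $|\cdot|$. It is convenient to multiply all densities by $n$. Put
\[
f:=nf_{\bar G_n},\qquad \hat g:=n\hat f_n,\qquad V:=V_n(\bar G_n),\qquad D:=D_n(\bar G_n).
\]
Then $\E\sum_i\varphi(X_i)=\int\varphi f$, and $1\le V\le D$. Let $\Cc$ be the cone of functions $g=\phi_d*\nu$, where $\nu$ is a nonzero finite positive measure, and let $h^2(g):=\int(\sqrt g-\sqrt f)^2$. Set
\[
\tau:=\frac{\phi_d(0)}{16},\qquad\Omega:=\{f\ge\tau\},\qquad m_0:=\int_{\{f<2\tau\}}f\le V .
\]
Let $\HH:=L^2(\Omega,f(x)dx)$, with norm $\|\cdot\|$. Elements of $\HH$ are extended by zero outside $\Omega$. The relative error of $g\in\Cc$ is $z_g:=(g/f-1)1_\Omega$.

\subsection{Proof overview of the upper bound}

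The following expansion takes the place of the metric entropy bound of \cite{SG}.

\begin{theorem}\label{expand}
Let $\gamma:=1/(4d+2)$. There are a subspace $E\subset\HH$, countably many $v_l\in\HH$, and numbers $s_l\in(0,1/2]$, with
\[
\dim E+\sum_l\big(s_l+\|v_l\|^2\big)\le CD,
\]
such that for every $g\in\Cc$ we can write $z_g=e+\sum_la_lv_l$ with $e\in E$ and
\[
\sum_l|a_l|^\gamma\log(1/s_l)\le C\sqrt{D\,(D+h^2(g))}.
\]
\end{theorem}

To see why this should hold, suppose that $f$ has $k$ components. A nonnegative test function $Q$ that vanishes at the $k$ atoms controls how much mass a nearby mixture can place elsewhere. For $d=1$, squared polynomials are the classical choice (see, for example, \cite{WY}). In general we take for $Q(\theta)$ the squared distance from $e_\theta(x):=e^{\ip\theta x}$ to the span of the $k$ corresponding exponentials. We then need a space of dimension $O(k)$ that approximates every $e_\theta$ with error of order $Q(\theta)^2$, however the atoms are arranged. It is obtained by applying the next lemma twice.

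\begin{lemma}\label{square}
Let $\rho$ be a positive log-concave function on $\R^d$ with $\int e_\theta\rho<\infty$ for all $\theta$. For every $k$-dimensional subspace $E_0\subset L^2(\rho)$ there is a subspace $E_1\subset L^2(\rho*\rho)$ of dimension at most $Ck$ such that
\[
\dist_{L^2(\rho*\rho)}(e_\theta,E_1)\le2\,\dist_{L^2(\rho)}(e_\theta,E_0)^2\qquad\text{for all }\theta\in\R^d.
\]
\end{lemma}

This is a metric counterpart of the algebraic fact that squaring an ideal of polynomials in $d$ variables multiplies its codimension by at most $2^d$. The remaining error is expanded in Taylor series on cells adapted to $f$. Essentially $O(V)$ cells are needed.

Following van de Geer's treatment of convex models \cite{vdG}, we study the likelihood through the bounded statistic
\[
\Lambda(g):=2\sum_{i=1}^n\frac{g(X_i)-f(X_i)}{g(X_i)+f(X_i)}.
\]

\begin{proposition}\label{process}
{\rm(a)} For $t>0$, with probability at least $1-e^{-t}$,
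\[
\Lambda(g)\le-h^2(g)/32+C(D+t)\qquad\text{for all }g\in n\M .
\]
{\rm(b)} For every $\lambda\ge1$,
\[
\E\sup_{g\in n\M}\{\Lambda(g)-C_\lambda h^2(g)\}\le C\lambda^{-1/2}D+3m_0 .
\]
\end{proposition}

The proof is a PAC-Bayesian argument with a localized prior, in the spirit of Catoni \cite{Ca}. Concavity of $\Lambda$ lets us perturb $z_g$ by an amount comparable to its own size, so no logarithm is lost. Part (a) gives the upper bound.

\subsection{Proof overview of the lower bound}

In view of part (b), it suffices to show that $\E\Lambda(\hat g)\ge cD-Cm_0$ and that the risk controls $m_0$. The latter holds because the NPMLE must put mass near each isolated observation. For the former we exhibit mixtures that fit the data well. Adding small components at $cV$ locations gains $cV$. If $D$ is much larger than $V$, then the mixtures near $f$ must form a set of large Gaussian width. Otherwise the $M^*$ bound and Carath\'eodory's theorem would approximate $f$ with too few components.

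\appendix

\section{Proofs of results in Section \ref{sec:main}}\label{app:main}

We use the following notation and facts. The letter $q$ ranges over the unit cubes of the integer lattice. We put
\[
F:=1+f,\qquad U(x):=\log F(x)+|x|^2,\qquad Y(z):=\sum_i\{z(X_i)-\E z(X_i)\}.
\]
If $g\in\Cc$ or $g=F$, then $\log g+|\cdot|^2/2$ is convex, because mixtures of log-convex functions are log-convex. Hence $\nabla^2U\succeq I_d$, and
\begin{equation}\label{tangent}
g(y)\ge g(x)\exp\{\ip{\nabla\log g(x)}{y-x}-|y-x|^2/2\}.
\end{equation}
In particular, $g\ge e^{-1/2}g(x)$ on half of each ball $B(x,r)$ with $r\le1$. So a $1$-separated subset of $\Omega$ has at most $CV$ points, and
\begin{equation}\label{fat}
\int e^{-\alpha\,\dist(x,\Omega)}dx\le C_\alpha V\qquad(\alpha>0).
\end{equation}
The standard facts (L1)--(L4) on log-concave measures are listed in Appendix \ref{app:aux}.

\subsection{Proof of Proposition \ref{process} and of the upper bounds in Theorem \ref{main}}

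Define
\[
\ell(s):=\begin{cases}s^2,&|s|\le1,\\2|s|-1,&|s|>1,\end{cases}\qquad
u(s):=\begin{cases}2s/(2+s),&s\ge-1,\\4s+2,&s<-1.\end{cases}
\]
The function $\ell$ is even and convex, with $\ell(s)\le s^2$ and $\ell(2s)\le4\ell(s)$. The function $u$ is concave, with $0\le u'\le4$ and $\ell(s)/4\le s-u(s)\le2\ell(s)$. For $s\ge-1$ we have
\[
|u(s)|\le2,\qquad u(s)^2\le4\ell(s),\qquad(\sqrt{1+s}-1)^2\le\ell(s)\le C(\sqrt{1+s}-1)^2.
\]
Note that $\Lambda(g)=\sum_iu(g(X_i)/f(X_i)-1)$. Put $R(z):=\int\ell(z)f$, so that $R(z_g)\le Ch^2(g)$.

Take $E,v_l,s_l$ from Theorem \ref{expand}. Let $\Pi$ be the law of independent variables $b_l$, where $b_l$ is standard Cauchy with probability $s_l$ and standard normal otherwise. Bound the density of $b_l$ from below by its normal part if $|a_l|\le1$, and by its Cauchy part if $|a_l|>1$. This gives, for any sequence $a$,
\begin{equation}\label{klb}
\KL(N(a,I)\,\|\,\Pi)\le2\sum_ls_l+C\sum_l|a_l|^\gamma\log(1/s_l).
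\end{equation}
Under $\Pi$ only finitely many $b_l$ come from the Cauchy part. So $\sum_l b_lv_l$ converges almost surely, both in $\HH$ and at almost every fixed $x$. By continuity of $\Lambda$ and $h^2$, it is enough to treat countably many $g$, with weakly dense mixing measures. Their expansions hold almost surely at the data points.

\medskip\noindent\textbf{A random perturbation.}
Fix $\lambda,\beta>0$ and put $\delta:=\beta^{-1/2}$. Let $\xi\in E$ have density $Z_0^{-1}e^{-\beta R(\cdot)}$, and let $\zeta_l$ be standard normal variables, all independent of each other and of the data. Set
\[
\omega:=\xi+\delta\sum_l\zeta_lv_l .
\]
By (L2), $\E R(\xi)\le\dim E/\beta$, and hence $\E R(\omega)\le CD/\beta$. For almost every $x$, the variable $\omega(x)$ is symmetric and log-concave. Call its variance $\sigma^2(x)$. Jensen's inequality and (L1) give $\int\ell(\sigma)f\le CD/\beta$.

Let $\Omega':=\{x\in\Omega:\sigma(x)\le c_1/(1+\lambda)\}$. By (L1) we can choose the constant $c_1\le1$ so that
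\begin{equation}\label{mgf}
\E e^{t\omega(x)}\le1+Ct^2\sigma^2(x)\qquad(x\in\Omega',\ |t|\le2\lambda).
\end{equation}
Put $m':=\int_{\R^d\setminus\Omega'}f$ and
\[
W:=\sum_i\big[1\{X_i\notin\Omega'\}+\sigma^2(X_i)1\{X_i\in\Omega'\}\big].
\]
This is a sum of independent $[0,1]$-valued variables, and
\begin{equation}\label{trim}
\int_{\Omega'}\sigma^2f\le\frac{CD}\beta,\qquad m'\le\E W\le m_0+\frac{C(1+\lambda)^2D}{\beta}.
\end{equation}

\noindent\textbf{Change of measure.}
Let
\[
\Psi(z):=\sum_{i:X_i\in\Omega'}u(z(X_i))-\int_{\Omega'}zf,\qquad\psi(s):=e^{\lambda u(s)}-1-\lambda s .
\]
Independence and $1+x\le e^x$ give $\E\exp\{\lambda\Psi(z)-\int_{\Omega'}\psi(z)f\}\le1$ for each fixed $z$. For $e'\in E$ and a sequence $b$, write $z':=e'+(\delta/2)\sum_lb_lv_l$. Consider the measure
\[
\Pi'(de',db):=Z_0^{-1}e^{-\beta R(z')}\,de'\,\Pi(db).
\]
Its mass is at most one. Indeed, by (L4) the function $w\mapsto\int_Ee^{-\beta R(e'+w)}de'$ is even and log-concave, so it is largest at $w=0$. Therefore
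\[
\Xi:=\log\int\exp\Big\{\lambda\Psi(z')-\int_{\Omega'}\psi(z')f\Big\}d\Pi'\qquad\text{satisfies}\qquad\E e^\Xi\le1 .
\]

Now fix $g\in n\M$, with $z:=z_g=e+\sum_l a_lv_l$. Take $e'=(e+\xi)/2$ and $b=a/\delta+\zeta$, so that $z'=(z+\omega)/2$. We write $\E_\omega$ for expectation over $(\xi,\zeta)$ alone. The relative entropy of the law of $(e',b)$ with respect to $\Pi'$ is
\[
\kappa_g=(\dim E)\log2-\beta\E_\omega R(\xi)+\beta\E_\omega R(z')+\KL(N(a/\delta,I)\,\|\,\Pi).
\]
Convexity of $R$, \eqref{klb} and Theorem \ref{expand} show that
\begin{align*}
\kappa_g&\le CD+C\beta h^2(g)+C\beta^{\gamma/2}\sqrt{D(D+h^2(g))}\\
&\le C(1+\beta^{\gamma/2}+\beta^{\gamma-1})D+C\beta h^2(g).
\end{align*}
The Donsker--Varadhan inequality gives
\[
\lambda\E_\omega\Psi(z')\le\Xi+\kappa_g+\int_{\Omega'}\E_\omega\psi(z')f .
\]
We bound the two expectations. Since $\Psi$ is concave and $u(s)\ge s-2s^2$,
\[
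\E_\omega\Psi(z')\ge\tfrac12\Psi(z)-\sum_{i:X_i\in\Omega'}\sigma^2(X_i).
\]
Since $u(z')\le u(z/2)+u'(z/2)\omega/2$, inequality \eqref{mgf} gives
\[
\E_\omega\psi(z')\le\psi(z/2)+C\lambda^2\sigma^2e^{\lambda u(z/2)}\qquad\text{on }\Omega'.
\]
Finally, $u\le2$ and $\int g=\int f$ imply
\[
\Lambda(g)\le\Psi(z)+m'-\int_{\R^d\setminus\Omega'}g+2\,\#\{i:X_i\notin\Omega'\}.
\]
Altogether, simultaneously for all $g$,
\begin{equation}\label{master}
\Lambda(g)\le\frac2\lambda\Big\{\Xi+\kappa_g+\int_{\Omega'}\big[\psi(z/2)+C\lambda^2\sigma^2e^{\lambda u(z/2)}\big]f\Big\}-\int_{\R^d\setminus\Omega'}g+m'+2W .
\end{equation}

\noindent\textbf{Proof of (a).}
Take $\lambda=1/32$. For $s\ge-1$,
\[
\psi(s)\le\lambda(u(s)-s)+\lambda^2u(s)^2\le-\lambda\ell(s)/8 .
\]
Also $\ell(z/2)\ge\ell(z)/4$ and $h^2(g)\le\int_{\Omega'}\ell(z)f+\int_{\R^d\setminus\Omega'}g+m'$. So \eqref{master} and \eqref{trim} yield
\[
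\Lambda(g)\le-(1/16-C\beta)h^2(g)+C_\beta D+64\,\Xi+2W .
\]
Fix $\beta$ with $C\beta\le1/32$. The claim follows from Markov's inequality, as $\E e^\Xi\le1$ and $\E e^W\le e^{2\E W}$.

\medskip\noindent\textbf{Proof of (b).}
Take $\beta=\lambda^3$. Then $\kappa_g\le C\lambda^{1/2}D+C_\lambda h^2(g)$. For $s\ge-1$ we have $\psi(s)\le C_\lambda\ell(s)$ and $e^{\lambda u(s)}\le3+C_\lambda\ell(s)$. Also $\lambda\sigma\le1$ on $\Omega'$. Insert these bounds in \eqref{master}, and use \eqref{trim} and $\E\Xi\le0$. \qed

\medskip\noindent\textbf{The upper bounds in Theorem \ref{main}.}
Let $\tilde f\in\M$ and $g=n\tilde f$. Since $(\tilde f+f_{\bar G_n})/2\in\M$,
\begin{equation}\label{basic}
\sum_i\log\frac{\tilde f(X_i)}{\hat f_n(X_i)}\le\sum_i\log\frac{2g(X_i)}{g(X_i)+f(X_i)}\le\frac{\Lambda(g)}2 .
\end{equation}
Part (a) now gives \eqref{main.tail}. Taking $\tilde f=\hat f_n$ and integrating over $t$ gives the upper bound in \eqref{main.eq}. \qed

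\subsection{Proof of the lower bound in Theorem \ref{main}}

Let $r:=\E h^2(\hat g)$. We must show that $r\ge cD$. The first order condition for the NPMLE \cite{L} is $\sum_i\phi_d(X_i-\theta)/\hat f_n(X_i)\le n$ for all $\theta$. It implies
\begin{equation}\label{kkt}
\sum_i\frac{g(X_i)}{\hat g(X_i)}\le\int g\quad(g\in\Cc),\qquad\text{and}\qquad\hat g(X_i)\ge\phi_d(0)=16\tau .
\end{equation}
Below, $A\ge1$ is the function of Lemma \ref{lemA}. It satisfies $\vol\{A>M\}\le CV/M$ for $M\ge2$.

\medskip\noindent\textbf{Step 1: for every $\eta>0$ we have $m_0\le\eta V+C_\eta r$.}
Suppose that $f(X_i)<2\tau$ and $A(X_i)\le M$. By Lemma \ref{lemA}, $\nabla\log F$ varies by at most $CM$ on $B(X_i,1)$. Since $\log F\ge0$ and $\log F(X_i)\le1$, it follows that $|\nabla\log F|\le CM$ on that ball. Hence $f\le4\tau$ on $B(X_i,c/M)$. By \eqref{kkt} and \eqref{tangent}, $\hat g\ge9\tau$ on half of this smaller ball. So
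\[
\int_{B(X_i,1)}(\sqrt{\hat g}-\sqrt f)^2\ge cM^{-d}.
\]
Let $m_q\le1$ be the integral of $f$ over $q\cap\{f<2\tau,\ A\le M\}$. This set contains an observation with probability at least $1-e^{-m_q}\ge m_q/2$. Summing over $q$ gives $\sum_qm_q\le CM^dr$. Therefore $m_0\le CM^dr+CV/M$, which proves the claim.

\medskip\noindent\textbf{Step 2: comparison with other mixtures.}
For $a>0$ and $|s|\le1/2$,
\[
1-(1+s)/a\le u(a-1)-s+s^2 .
\]
Indeed, with $w=1-1/a<1$ this reads $sw\le s^2+w^2/(2-w)$. The last fraction is at least $w^2/4$ when $w\ge-2$, and at least $|w|/2$ when $w<-2$.

By \eqref{kkt}, $n-\int g\le\sum_i\{1-g(X_i)/\hat g(X_i)\}$. Apply the inequality above to the terms with $X_i\in\Omega$, and bound the other terms by $1$. We find that every $g\in\Cc$ with $|z_g|\le1/2$ satisfies
\begin{equation}\label{compare}
\Lambda(\hat g)+3\,\#\{i:X_i\notin\Omega\}\ \ge\ Y(z_g)-\sum_iz_g(X_i)^2-\int_{\Omega^c}(g-f).
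\end{equation}
Here $g$ may depend on the data.

\medskip\noindent\textbf{Step 3: $\E\Lambda(\hat g)\ge cV-Cm_0$.}
Since $\Lambda(\hat g)\ge0$ by \eqref{basic}, we may assume $m_0\le V/2$. Then the set $\{f\ge2\tau,\ A\le M\}$ has volume at least $V/4$ for a suitable constant $M$. Choose in it a $1$-separated set $y_1,\dots,y_J$ with $J\ge cV$. Define two elements of $\Cc$ for each $j$:
\[
g_j(x):=\sqrt{f(y_j)}\exp\big\{\tfrac12\ip{\nabla\log f(y_j)}{x-y_j}-\tfrac12|x-y_j|^2\big\},\qquad g_j'(x):=g_j(x)e^{(x-y_j)_1}.
\]
By \eqref{tangent}, both are at most $C\sqrt{f(x)}\,e^{-|x-y_j|^2/8}$.

The function $-\log(g_j^2/f)$ is convex and vanishes at $y_j$ together with its gradient. Its value at $x$ is therefore at most its symmetric second difference. As $f\le F$, that is at most
\[
U(x)+U(2y_j-x)-2U(y_j)+2\log\{F(y_j)/f(y_j)\}.
\]
By Lemma \ref{lemA} this is at most $C$ on $B(y_j,1)$. Half of this ball lies in $\Omega$. Thus $z_j:=1_\Omega g_j/f$ and $z_j':=1_\Omega g_j'/f$ satisfy $\int\min(z_j,z_j')^2f\ge c$.

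Next, for each $i$,
\[
\Var\,z_j(X_i)+\Var\,z_j'(X_i)\ge c\,\E\min(z_j,z_j')^2(X_i).
\]
If this failed for a small absolute $c$, Chebyshev's inequality would put both variables within ten percent of their means with probability at least $0.8$. The first coordinate of $X_i$ would then lie in a fixed interval of length $1/2$ with probability at least $0.8$. This is impossible, as its density is at most $(2\pi)^{-1/2}$.

Summing over $i$, and exchanging the names of $g_j$ and $g_j'$ if necessary, we get $\Var\,Y(z_j)\ge c$. Since $z_j\le C$ and $\|z_j\|\le C$, we also have $\E Y(z_j)^4\le C$. H\"older's inequality then gives $\E Y(z_j)_+\ge c$.

Take $g:=f+t\sum_j1\{Y(z_j)>0\}g_j$. The function $\varphi:=\sum_je^{-|\cdot-y_j|^2/8}$ satisfies $\varphi\le C$ and $\int\varphi^2\le CJ$, and $0\le g-f\le Ct\varphi\sqrt f$. So $|z_g|\le1/2$ for $t\le c$, and
\[
\E\sum_iz_g(X_i)^2\le Ct^2J,\qquad\int_{\Omega^c}(g-f)\le Ct\sqrt{Jm_0}\le C(t^2J+m_0).
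\]
By \eqref{compare}, $\E\Lambda(\hat g)\ge ctJ-Ct^2J-Cm_0$. Take $t$ to be a small constant.

\medskip\noindent\textbf{Step 4: there is $\epsilon=\epsilon_d>0$ such that $V\le\epsilon D$ implies $\E\Lambda(\hat g)\ge cD-3m_0$.}
The quadratic form $z\mapsto\sum_i(\E z(X_i))^2$ on $\HH$ has trace $\sum_i\int_\Omega f_{G_i}^2/f\le\vol(\Omega)\le CV$. So it has at most $CV$ eigenvalues above $1/2$. Let $\mathcal K$ be the set of $g\in n\M$ such that:
\begin{itemize}
\item $z_g$ is orthogonal to the corresponding eigenvectors;
\item $\int_{\Omega^c}(g-f)=0$;
\item $g$ satisfies the equations of Lemma \ref{ratio}.
\end{itemize}
These are at most $CV$ linear equations, and $f$ satisfies them. For $g,g'\in\mathcal K$,
\begin{equation}\label{Kprop}
|z_g|\le C,\qquad h^2(g)\le\|z_g\|^2+2V,\qquad\Var\,Y(z_g-z_{g'})\ge\tfrac12\|z_g-z_{g'}\|^2 .
\end{equation}
Let $\Z:=\{z_g:g\in\mathcal K,\ \|z_g\|^2\le D/4\}$, and let $N(\varepsilon)$ be the largest size of an $\varepsilon$-separated subset of $\Z$.

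\emph{An upper bound on the entropy.} We claim that
\begin{equation}\label{entropy}
\log N(\delta\sqrt D)\le CD/\delta\qquad(0<\delta\le1).
\end{equation}
Let $P^\perp$ be the projection onto $E^\perp$, and let $z=e+\sum_l a_lv_l\in\Z$. The event
\[
\Big\|P^\perp z-\delta\sum_lb_lP^\perp v_l\Big\|\le C\delta\sqrt D
\]
has probability at least $1/2$ when $b\sim N(a/\delta,I)$. By \eqref{klb}, Theorem \ref{expand} and the data processing inequality, its $\Pi$-probability is at least $\exp(-CD\delta^{-\gamma})$. These events are disjoint for points of $P^\perp\Z$ that are $3C\delta\sqrt D$ apart. The projection of $\Z$ onto $E$ lies in a ball of radius $\sqrt D$ in dimension at most $CD$. Together, and after rescaling $\delta$, these two facts give \eqref{entropy}.

\emph{A lower bound on the entropy.} By \eqref{entropy} there is a finite rank orthogonal projection $P$ with $\|z-Pz\|\le\sqrt D/8$ on $\Z$. Let $w$ be the Gaussian width of $P\Z$, and put $k:=\lceil D/4\rceil$. By the $M^*$ bound \cite[Theorem 9.4.2]{Ve}, there are $k$ linear functionals such that every point of $P\Z$ in their common kernel has norm at most $Cw/\sqrt k$.

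Suppose that $w\le c_2D$, with $c_2$ so small that this norm is at most $\sqrt D/8$. Then every $z\in\Z$ with $Pz$ in the kernel has $\|z\|\le\sqrt D/4$. Since $\mathcal K$ is convex and contains $f$, the same bound holds for every $z_g$ with $g\in\mathcal K$ and $Pz_g$ in the kernel.

All the conditions on $g=nf_G$ have the form $\int\varphi\,dG=\int\varphi\,d\bar G_n$ with $\varphi$ bounded and continuous. By Carath\'eodory's theorem they have a solution $G$ with at most $k+CV$ atoms. By \eqref{Kprop},
\[
K_n(\bar G_n)\le k+CV+D/16+2V\le D/2+CV .
\]
This contradicts $K_n(\bar G_n)=D-V$ if $\epsilon$ is small. Hence $w>c_2D$.

On the other hand, Dudley's bound \cite[Theorem 8.1.3]{Ve} and \eqref{entropy} give, for $0<\eta\le1$,
\[
w\le C\int_0^{\sqrt D}\sqrt{\log N(\varepsilon)}\,d\varepsilon\le C\sqrt\eta\,D+C\sqrt{D\log N(\eta\sqrt D)} .
\]
Taking $\eta$ to be a small constant, we obtain a $c\sqrt D$-separated set $\Z_0\subset\Z$ with $cD\le\log|\Z_0|\le CD$.

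\emph{Conclusion of Step 4.} Lemma \ref{minor} and \eqref{Kprop} give $\E\max_{z\in\Z_0}Y(z)\ge cD$. The elements of $\Z_0$ are bounded by $C$, so the usual exponential moment bound for a maximum gives
\[
\E\max_{z\in\Z_0}\sum_iz(X_i)^2\le C(D+\log|\Z_0|)\le CD .
\]
Apply \eqref{compare} to $f+t(g-f)$, where $g\in\mathcal K$ is such that $z_g$ maximizes $Y$ over $\Z_0$. For $t\le c$ we get $\E\Lambda(\hat g)\ge ctD-Ct^2D-3m_0$. Take $t$ to be a small constant.

\medskip\noindent\textbf{Step 5: end of the proof.}
Steps 3 and 4 give $\E\Lambda(\hat g)\ge cD-Cm_0$ in all cases. By Proposition \ref{process}(b) and Step 1,
\[
cD\le C\lambda^{-1/2}D+C_\lambda r+C\eta D+C_\eta r .
\]
Choose $\lambda$ large and $\eta$ small, depending only on $d$. Then $r\ge cD$. \qed

\subsection{Proof of Corollary \ref{corS}}

Put $b:=\sqrt{\log n}$. Cover $S$ by $N\le Cb^{-d}\vol(S^b)$ balls of radius $b$. Split $\bar G_n$ into $N$ pieces carried by these balls and a remainder of mass $\bar G_n(S^c)$.

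The function $\min(1,\cdot)$ is subadditive, and each piece contributes at most $\int\min\{1,ne^{-(|x|-b)_+^2/2}\}dx\le Cb^d$. Hence $V\le CNb^d+n\bar G_n(S^c)$.

Next, apply Lemma \ref{moments} with $m=\lceil C\log n\rceil$ to each piece, and move the remainder to a single point. The resulting mixture has at most $CN(\log n)^d$ components. Its $L^1$ error, which bounds its squared Hellinger error, is at most $1/n+2\bar G_n(S^c)$. Theorem \ref{main} now gives \eqref{corS.eq}.

For the last assertion, apply \eqref{corS.eq} to $S^M$. We have $\vol(S^{2M})\le CM^d\vol(S^1)$ by a covering argument, and $\bar G_n((S^M)^c)\le(\mu_p/M)^p$ by Markov's inequality. \qed

\subsection{Proof of Corollary \ref{cork}}

The function $v(t):=\int\min(1,t\phi_d)$ is concave, and $v(t)\asymp(\log et)^{d/2}$ for $t\ge1$. If $G$ has weights $w_1,\dots,w_k$, then $K_n(G)\le k$ and
\[
V_n(G)\le\sum_jv(nw_j)\le k\,v(n/k).
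\]
With equal weights, $V_n(G)$ tends to $k\,v(n/k)$ as the distances between the atoms tend to infinity. Finally, Jensen's inequality gives $V_n(G)\ge v(n)$ for every $G$. Apply Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cors}}

Constants may depend on $S$ here, and we may assume that $n$ is large. The two preceding proofs show that $V_n(G)\asymp(\log n)^{d/2}$. The Zariski closure of $S$ has dimension $s$ \cite[Section 2.8]{BCR}. So the polynomials of degree at most $m$ restrict to a space of dimension $O(m^s)$ on $S$. Lemma \ref{moments}, with $m=\lceil C\log n/\log\log n\rceil$, gives $K_n(G)\le C(\log n/\log\log n)^s$.

It remains to find $G$ that attains this order when $s\ge1$. For $s=d$, bounds of this kind are due to Ma, Wu and Yang \cite{MWY}. By cell decomposition, the projection of $S$ onto some $s$ coordinates contains a cube. After relabelling and translating, choose $G$ on $S$ so that $(\theta_1,\dots,\theta_s)$ is uniform on $[-a,a]^s$, with $a\le1$.

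Let $G'$ have fewer than $\binom{m+s}{s}$ atoms. There is a polynomial $p$ of degree at most $m$ such that
\[
T(\theta):=p\big(m\sin(\theta_1/m),\dots,m\sin(\theta_s/m)\big)^2
\]
vanishes at these atoms and $\int T\,dG=1$. Under $G$, the argument of $p$ has density at least $c$ on $[-a/2,a/2]^s$. Expanding $p$ in Legendre polynomials on this cube shows that $|p|\le(Cm)^m$ on $[-m,m]^s$.

Thus $T$ is a trigonometric polynomial bounded by $(Cm)^{2m}$, with at most $(4m+1)^s$ frequencies, all in $[-2,2]^s$. Hence $T=\phi_d*\varphi$ with $|\varphi|\le(Cm)^{2m}$, and
\[
1=\int\varphi\,(f_G-f_{G'})\le2(Cm)^{2m}\,\hel(f_G,f_{G'}).
\]
For $m=\lfloor c\log n/\log\log n\rfloor$ this gives $n\hel^2(f_G,f_{G'})\ge\sqrt n$. So $K_n(G)\ge\min\{\binom{m+s}s,\sqrt n\}$. \qed

\section{Main Approximation Results and Proofs}\label{app:exp}

We may assume that $\Omega$ has positive volume. For $g=\phi_d*\nu$, put $d\tilde\nu:=\phi_d(\theta)\,d\nu(\theta)$, so that
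\[
g(x)e^{|x|^2/2}=\int e_\theta(x)\,d\tilde\nu(\theta).
\]
Define
\[
L_x(\theta):=\ip\theta x-U(x)/2,\qquad\Phi(\theta):=\max_xL_x(\theta).
\]
The maximum is attained at the point $x^*(\theta)$ where $\nabla U=2\theta$. Since $\nabla^2U\succeq I_d$,
\begin{equation}\label{strong}
L_x(\theta)\le\Phi(\theta)-|x-x^*(\theta)|^2/4 .
\end{equation}

\subsection{A test function vanishing at the atoms}

Choose $f_0\in n\M_k$ with $k+h^2(f_0)\le2D$. With $A$ as in Lemma \ref{lemA}, let
\[
U_1:=U-3d\log A,\qquad\rho(y):=e^{-U_1(4y)/4}.
\]
We have $\nabla^2U_1\succeq I_d/2$, so $\rho$ is log-concave and has all exponential moments. Let $E_0\subset L^2(\rho)$ be spanned by the $e_\theta$ with $\theta$ an atom of $f_0$, and set
\[
Q(\theta):=\dist_{L^2(\rho)}(e_\theta,E_0)^2 .
\]

The fourfold convolution $\rho^{*4}(x)$ is the integral of $\exp\{-\frac14\sum_{i=1}^4U_1(x+4\eta_i)\}$ over $\eta_1,\eta_2,\eta_3$, where $\eta_4=-\eta_1-\eta_2-\eta_3$. Restrict the integral to $|\eta_1|,|\eta_2|,|\eta_3|\le1/(12A(x))$. The linear terms cancel, so by Lemma \ref{lemA} the exponent is at least $-U_1(x)-C$. Hence
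\[
\rho^{*4}\ge cA^{-3d}e^{-U_1}=ce^{-U}.
\]
Apply Lemma \ref{square} to $\rho$, and then to $\rho*\rho$, which is log-concave by (L4). Restricting to $\Omega$, we obtain a subspace $E'$ of $\HH':=L^2(\Omega,e^{-U})$ with
\begin{equation}\label{Q2}
\dim E'\le CD,\qquad\dist_{\HH'}(e_\theta,E')\le CQ(\theta)^2\quad\text{for all }\theta .
\end{equation}

For $g\in\Cc$, define
\[
H(y):=\int e^{-|x-y|^2/16}\big\{(\sqrt g-\sqrt f)^2+(\sqrt{f_0}-\sqrt f)^2\big\}(x)\,dx .
\]
Then $\sum_q\sup_qH\le C(D+h^2(g))$.

\begin{lemma}\label{test}
For every $g=\phi_d*\nu\in\Cc$ and every $y\in\R^d$,
\[
\int Q(\theta)e^{L_y(\theta)/2}\,d\tilde\nu(\theta)\le CA(y)^{2d}(1+H(y)).
\]
\end{lemma}

\begin{proof}
Let $P_0$ be the projection onto $E_0$. The formula $Q(z)=\int\{(I-P_0)e_z\}^2\rho$ extends $Q$ to an entire function on $\mathbb C^d$. By \eqref{strong} and the Lipschitz property of $\log A$,
\[
|Q(\theta+is)|\le\int e_{2\theta}\,\rho=4^{-d}\int e^{L_x(\theta)/2}A(x)^{3d/4}dx\le Ce^{\Phi(\theta)/2}A(x^*(\theta))^d .
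\]
Let $b(z):=\prod_{j\le d}(\sinh z_j/z_j)^2$. Then $b\ge1$ on $\R^d$, and
\[
|b(\theta+is)|\le Ce^{2\sqrt d|\theta|}\prod_j(1+s_j^2)^{-1}.
\]
For $\delta>0$ put
\[
T(z):=Q(z)\,e^{L_y(z)/2}\,b\big(\delta(z-\nabla U(y)/2)\big),\qquad
\varphi(x):=\frac1{(2\pi)^d}\int T(\theta+is)e^{-\ip{\theta+is}x}ds .
\]
By Cauchy's theorem, $\varphi(x)$ does not depend on $\theta$. Choose $\theta=\nabla U(x)/2$, so that $x^*(\theta)=x$ and $\Phi(\theta)-\ip\theta x=-U(x)/2$. Using \eqref{strong} for $L_y(\theta)$, we obtain
\[
|\varphi(x)|\le C\delta^{-d}A(x)^d\exp\big\{-U(x)/2-|x-y|^2/8+\sqrt d\,\delta\,|\nabla U(x)-\nabla U(y)|\big\}.
\]
Take $\delta=c/A(y)$. By Lemma \ref{lemA}, the last term in the exponent is at most $1+|x-y|^2/32$, and $A(x)\le A(y)e^{C|x-y|}$. Thus
\[
|\varphi(x)|\,e^{|x|^2/2}\le CA(y)^{2d}e^{-|x-y|^2/16}F(x)^{-1/2}.
\]
Fourier inversion gives $T(\theta)=\int\varphi\,e_\theta$. Since $T$ vanishes at the atoms of $f_0$, Fubini's theorem yields
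\[
\int T\,d\tilde\nu=\int\varphi(x)e^{|x|^2/2}\{g(x)-f_0(x)\}dx .
\]
Now $|g-f|/\sqrt F\le1+2(\sqrt g-\sqrt f)^2$, and the same holds with $f_0$ in place of $g$. As $T\ge Qe^{L_y/2}$ on $\R^d$, the lemma follows.
\end{proof}

\subsection{Cells adapted to the true density}

Let $\pi_\theta$ be the probability density proportional to $x\mapsto e^{2L_x(\theta)}$. Denote its mean by $\bar x(\theta)$ and its covariance by $\Sigma_\theta$. This exponential family has full support and all exponential moments. So $\bar x$ is a bijection of $\R^d$, and its Jacobian is $2\Sigma_\theta$. By (L3), $\Sigma_\theta\preceq I_d$. By (L2), Jensen's inequality and \eqref{strong},
\begin{equation}\label{meanmode}
\Phi(\theta)\le L_{\bar x(\theta)}(\theta)+d/2,\qquad|\bar x(\theta)-x^*(\theta)|\le C .
\end{equation}
Our cells come from the local norms $|\eta|_\theta^2:=\ip\eta{\Sigma_\theta\eta}$, which are familiar from the entropic barrier \cite{BE}.

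\begin{lemma}\label{cells}
There are a countable Borel partition $\{\Theta_j\}$ of $\R^d$ and points $\theta_j$ with the following properties, where $\pi_j:=\pi_{\theta_j}$, $x_j:=\bar x(\theta_j)$ and $r_j:=\dist(x_j,\Omega)$.

{\rm(i)} If $\theta\in\Theta_j$, then $|\bar x(\theta)-x_j|\le C$, $\KL(\pi_\theta\|\pi_j)\le C$, and
\[
\big\|\ip{\theta-\theta_j}{\cdot-x_j}^p\big\|_{L^4(\pi_j)}\le2^{-p}p!\qquad(p=0,1,\dots).
\]

{\rm(ii)} For every $\alpha>0$ and every function $\varphi\ge0$,
\[
\sum_je^{-\alpha r_j}\sqrt{1+\varphi(x_j)}\le C_\alpha\Big\{V\Big(V+\sum_q\sup_q\varphi\Big)\Big\}^{1/2}.
\]
\end{lemma}

\begin{proof}
By (L1), the variable $\ip\eta{\cdot-\bar x(\theta)}$ has $L^p(\pi_\theta)$ norm at most $Cp|\eta|_\theta$. Therefore $\|\pi_{\theta+\eta}/\pi_\theta-1\|_{L^2(\pi_\theta)}\le C|\eta|_\theta$ when $|\eta|_\theta$ is small. By Cauchy--Schwarz and (L1), we can fix a constant $c_0$ such that
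\[
\tfrac12\Sigma_\theta\preceq\Sigma_{\theta+\eta}\preceq2\Sigma_\theta\qquad\text{whenever }|\eta|_\theta\le3c_0 .
\]
Decreasing $c_0$ if necessary, the three bounds in (i) hold whenever $|\theta-\theta_j|_{\theta_j}\le3c_0$. The first of them uses $|\Sigma_\theta\eta|\le|\eta|_\theta$.

Take a maximal disjoint family of ellipsoids $\mathcal E_j:=\{\theta:|\theta-\theta_j|_{\theta_j}\le c_0\}$. The ellipsoid centered at an arbitrary $\theta$ meets some $\mathcal E_j$. Comparing the norms at a common point gives $|\theta-\theta_j|_{\theta_j}\le3c_0$. Assign $\theta$ to the first $j$ for which this inequality holds. This defines $\Theta_j$ and proves (i).

For (ii), let $N_q$ be the number of $j$ with $x_j\in q$. The formula for the Jacobian gives $\vol(\mathcal E_j)\,\vol(\bar x(\mathcal E_j))\ge c$. The sets $\bar x(\mathcal E_j)$ with $x_j\in q$ are disjoint and lie within distance $C$ of $q$. By Cauchy--Schwarz,
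\begin{equation}\label{Nq}
N_q^2\le C\sum_{j:x_j\in q}\vol(\mathcal E_j).
\end{equation}

Next, $\theta=x^*(\theta)+s/2$ with $s:=\nabla\log F(x^*(\theta))$. If $|s|>1$, then \eqref{tangent} gives $\log F(\theta)\ge3/8$, so $\theta\in\Omega$. In every case, therefore, $\dist(\theta,\Omega)\le\dist(x^*(\theta),\Omega)+1$. With \eqref{meanmode} this shows that $\dist(\theta,\Omega)\le r_j+C$ on $\mathcal E_j$.

Put $w_q:=e^{-\alpha\,\dist(q,\Omega)}$. By \eqref{Nq}, the disjointness of the $\mathcal E_j$, and \eqref{fat},
\[
\sum_qw_qN_q^2\le C_\alpha V,\qquad\sum_qw_q\le C_\alpha V .
\]
Apply Cauchy--Schwarz to $\sum_qw_qN_q(1+\sup_q\varphi)^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{expand}}

Let $E_{j,p}\subset\HH'$ be the sum of $E'$ and the space of products of $e_{\theta_j}$ with polynomials of degree less than $p$. In particular $E_{j,0}=E'$. For $\theta\in\Theta_j$,
\[
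e_\theta=e^{\ip{\theta-\theta_j}{x_j}}\,e_{\theta_j}\sum_{p\ge0}\frac{\ip{\theta-\theta_j}{\cdot-x_j}^p}{p!}.
\]
By \eqref{strong} and \eqref{meanmode}, $\|e_{\theta_j}\|_{L^2(e^{-U})}\le Ce^{L_{x_j}(\theta_j)}$. By (L1) and $\Sigma_{\theta_j}\preceq I_d$, we have $\pi_j(\Omega)\le Ce^{-cr_j}$. So H\"older's inequality and Lemma \ref{cells}(i) give
\[
\dist_{\HH'}(e_\theta,E_{j,p})\le Ce^{L_{x_j}(\theta)}\pi_j(\Omega)^{1/4}2^{-p}\le Ce^{L_{x_j}(\theta)}s_{jp}^4,
\qquad s_{jp}:=\tfrac12e^{-c(r_j+p)} .
\]
Taking the geometric mean with \eqref{Q2}, we get
\begin{equation}\label{gm}
\dist_{\HH'}(e_\theta,E_{j,p})\le C\,Q(\theta)\,e^{L_{x_j}(\theta)/2}\,s_{jp}^2\qquad(\theta\in\Theta_j).
\end{equation}

For each $(j,p)$, choose an orthonormal basis of $E_{j,p+1}\ominus E_{j,p}$. It has at most $(p+1)^d$ elements. List the elements of all these bases as $w_l$. If $w_l$ comes from $(j,p)$, put
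\[
s_l:=s_{jp},\qquad a_l:=s_l^{-1}\int_{\Theta_j}\ip{e_\theta}{w_l}_{\HH'}\,d\tilde\nu(\theta).
\]
Lemma \ref{cells}(ii) with $\varphi=0$ gives $\sum_ls_l\le CV$. By \eqref{gm} and Lemma \ref{test} with $y=x_j$,
\[
|a_l|\le Cs_lA(x_j)^{2d}(1+H(x_j))\le Cs_l\{A(x_j)+H(x_j)\}^{2d+1}.
\]
Recall that $(2d+1)\gamma=1/2$. Sum over $p$, and use Lemma \ref{cells}(ii) with $\varphi=A-1+H$ together with Lemma \ref{lemA}(i). This gives
\[
\sum_l|a_l|^\gamma\log(1/s_l)\le C\sum_je^{-cr_j}\sqrt{A(x_j)+H(x_j)}\le C\sqrt{V(D+h^2(g))}.
\]

The integral $\int e_\theta\,d\tilde\nu$ converges absolutely in $\HH'$, since $\phi_d(\theta)\|e_\theta\|_{\HH'}\le C$. The part over $\Theta_j$ lies in the closure of $\bigcup_pE_{j,p}$. Expanding each part and summing over $j$, we obtain
\[
g\,e^{|\cdot|^2/2}=e+\sum_la_ls_lw_l\qquad\text{with }e\in E'.
\]
Multiplication by $e^{-|x|^2/2}/f(x)$ maps $\HH'$ into $\HH$ with norm at most $(1+1/\tau)^{1/2}$. Let $v_l$ be the image of $s_lw_l$, and let $E$ be spanned by the image of $E'$ and by $1_\Omega$. Then $\|v_l\|\le Cs_l$, and all the assertions follow. \qed

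\subsection{Linear equations that bound the density ratio}

\begin{lemma}\label{ratio}
There are at most $CV$ bounded functions $\varphi_j$ such that every $g\in\Cc$ with $\int\varphi_j(g-f)=0$ for all $j$ satisfies $g\le Cf$ on $\Omega$.
\end{lemma}

\begin{proof}
Take $\varphi_j:=\pi_j/F$ for those $j$ for which $\bar x(\Theta_j)$ meets $\Omega$. These have $r_j\le C$, so by Lemma \ref{cells}(ii) there are at most $CV$ of them. The equations imply $\int(g/F)\pi_j\le1$.

Let $x\in\Omega$, and write $x=\bar x(\theta)$ with $\theta\in\Theta_j$. The function $\log g+|\cdot|^2$ is convex, and $\int U\pi_\theta\le U(x)+d$ by (L2). The inequalities of Jensen and of Donsker--Varadhan give
\[
\log\frac{g(x)}{F(x)}\le d+\int\pi_\theta\log\frac gF\le d+\KL(\pi_\theta\|\pi_j)+\log\int\frac gF\,\pi_j\le C .
\]
Finally, $F\le(1+1/\tau)f$ on $\Omega$.
\end{proof}

\section{Auxiliary results}\label{app:aux}

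We use four standard facts; see \cite{BGVV} for (L1) and (L4), and \cite{BL} for (L3).
\begin{itemize}
\item[(L1)] (Borell) A real log-concave variable $Z$ satisfies $(\E|Z|^p)^{1/p}\le Cp\,\E|Z|$ for $p\ge1$, with $C$ absolute.
\item[(L2)] If $X\in\R^m$ has density proportional to $e^{-W}$, with $W$ finite and convex, then $\E W(X)\le\min W+m$. To see this, use $W(x)-W(x_0)\le\ip{\nabla W(x)}{x-x_0}$ and integrate by parts.
\item[(L3)] (Brascamp--Lieb) If moreover $\nabla^2W\succeq I_m$, then $\mathrm{Cov}(X)\preceq I_m$.
\item[(L4)] (Pr\'ekopa) Marginals of log-concave functions are log-concave.
\end{itemize}

The first lemma says that the curvature of $\log F$ is bounded on average.

\begin{lemma}\label{lemA}
There is a smooth function $A\ge1$ on $\R^d$ such that:
\begin{itemize}
\item[\rm(i)] $\sum_q\sup_q(A-1)\le CV$;
\item[\rm(ii)] $|\nabla\log A|\le C$ and $\|\nabla^2\log A\|_{\rm op}\le1/(6d)$;
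\item[\rm(iii)] $|\nabla U(y)-\nabla U(x)|\le CA(x)(1+|y-x|)^2$ for all $x,y$.
\end{itemize}
\end{lemma}

\begin{proof}
Direct differentiation gives $\Delta\log F\ge(f/F)\Delta\log f\ge-d\min(1,f)$. Both $\nabla\log F$ and $\Delta\log F$ are integrable, so $\int\Delta\log F=0$. Hence $\kappa:=(\Delta\log F)_+$ satisfies $\int\kappa\le dV$. Put
\[
A:=1+\kappa*w,\qquad w(x):=(1+|x|^2/R^2)^{-(d+1)/2}.
\]
We have $|\nabla w|\le Cw/R$ and $\|\nabla^2w\|_{\rm op}\le Cw/R^2$. So (ii) holds for a large constant $R$, and then (i) is immediate.

For (iii), let $r\ge1$, so that $\int_{B(x,r)}\Delta U\le Cr^{d+1}A(x)$. The function
\[
b(y):=U(y)-U(x)-\ip{\nabla U(x)}{y-x}
\]
is convex and satisfies $0\le b(y)\le\ip{\nabla b(y)}{y-x}$. By the divergence theorem, its average over the boundary of $B(x,r)$ is at most $Cr^3A(x)$. Since $b$ is nonnegative and subharmonic, $b\le Cr^3A(x)$ on $B(x,r/2)$. By convexity, $|\nabla b|\le Cr^2A(x)$ on $B(x,r/4)$. Take $r=4(1+|y-x|)$.
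\end{proof}

\subsection{Proof of Lemma \ref{square}}

The map $J\varphi(y,y'):=\varphi(y+y')$ is an isometry from $L^2(\rho*\rho)$ into $L^2(\rho)\otimes L^2(\rho)$, and $Je_\theta=e_\theta\otimes e_\theta$. Let $P$ be the projection onto $E_0$, and put
\[
T:=\big((I-P)\otimes(I-P)\big)J .
\]
Then $\|Te_\theta\|=\dist(e_\theta,E_0)^2$. Since $J\varphi$ is symmetric,
\[
\|T\varphi\|^2\ge\|\varphi\|^2-2\|(P\otimes I)J\varphi\|^2 .
\]
We show below that
\begin{equation}\label{half}
\|(P\otimes I)J\varphi\|\le\|\varphi\|/2\qquad\text{on a subspace of codimension at most }Ck .
\end{equation}
Given this, $\|T\varphi\|^2\ge\|\varphi\|^2/2$ on that subspace. So the spectral subspace $E_1$ of $T^*T$ for the interval $[0,1/4]$ has dimension at most $Ck$. Moreover $\dist(\varphi,E_1)\le2\|T\varphi\|$ for all $\varphi$, which proves the lemma.

To prove \eqref{half}, write $\rho=e^{-W}$ and define
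\[
\Gamma_x(\eta):=W(x+\eta)+W(x-\eta)-2W(x),\qquad Z(x):=\int e^{-\Gamma_x}.
\]
The sublevel sets of $\Gamma_x$ are analogues of the Macbeath regions of a convex body. Use the coordinates $y=x+\eta$ and $y'=x-\eta$. Under $\rho\otimes\rho$, the conditional density of $\eta$ given $x$ is
\[
\frac{\rho(y)\rho(y')}{\rho*\rho(y+y')}=\frac{e^{-\Gamma_x(\eta)}}{Z(x)} .
\]
Let $\delta:=1/(32d)$ and $\mathcal N:=\{(y,y'):\Gamma_x((1+\delta)\eta)\le32d\}$. The function $\Gamma_x$ increases along rays. By a change of variables, (L2) and Markov's inequality, the conditional probability of $\mathcal N$ is at least $(1+\delta)^{-d}(1-1/32)\ge15/16$. Hence $1_{\mathcal N^c}J$ has operator norm at most $1/4$.

Now let $\varphi_1,\dots,\varphi_k$ be an orthonormal basis of $E_0$. The operator $(P\otimes I)1_{\mathcal N}J$ has squared Hilbert--Schmidt norm
\begin{equation}\label{HS}
\sum_{j=1}^k\int\varphi_j(y)^2\rho(y)\Big\{\int1_{\mathcal N}(y,y')\,\frac{e^{-\Gamma_x(\eta)}}{Z(x)}\,dy'\Big\}dy .
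\end{equation}
We claim that the inner integral is at most $C$.

First, $x\pm\zeta/2$ is the midpoint of $y\pm\zeta$ and $y'$. So convexity gives $\Gamma_x(\zeta/2)\le\Gamma_y(\zeta)/2+\Gamma_x(\eta)$ for every $\zeta$. Integrating over $\zeta$, we get
\[
e^{-\Gamma_x(\eta)}/Z(x)\le2^d/Z(y).
\]
Second, let $(y,y')\in\mathcal N$. After subtracting a supporting affine function at $x$, the function $W$ takes values in $[0,32d]$ on the segment with endpoints $x\pm(1+\delta)\eta$. Hence $\Gamma_y(\delta\eta)\le64d$. For fixed $y$, the points $y'=y-2\eta$ with this property form a set of volume at most $(2/\delta)^de^{64d}Z(y)$. The claim follows.

Thus \eqref{HS} is at most $Ck$, and at most $16Ck$ singular values of $(P\otimes I)1_{\mathcal N}J$ exceed $1/4$. Together with the bound on $1_{\mathcal N^c}J$, this proves \eqref{half}. \qed

\subsection{A minoration inequality and moment matching}

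The next lemma is a one-sided Sudakov inequality for bounded summands, similar to Talagrand's for Bernoulli processes \cite{T}. The proof uses Gibbs measures; for Gaussian processes, see Chu and Raginsky \cite{CR}.

\begin{lemma}\label{minor}
Let $\Z_0$ be a set of $N\ge2$ measurable functions bounded in absolute value by $B$. Suppose that $\Var\,Y(z-z')\ge a$ for all distinct $z,z'\in\Z_0$. Then, with an absolute constant $c$,
\[
\E\max_{z\in\Z_0}Y(z)\ge c\min(a/B,\ B\log N).
\]
\end{lemma}

\begin{proof}
By scaling we may take $B=1$. Let $y_i(z):=z(X_i)-\E z(X_i)\in[-2,2]$. Consider the probability vectors $p\propto e^Y$ and $p_{i,t}\propto e^{Y-(1-t)y_i}$ on $\Z_0$, for $0\le t\le1$. They are all within a factor $e^4$ of $p$, and $p_i:=p_{i,0}$ is independent of $X_i$. Writing $\langle\cdot\rangle_p$ for the average under $p$, we have
\begin{align*}
\langle y_i\rangle_p&=\langle y_i\rangle_{p_i}+\int_0^1\Var_{p_{i,t}}(y_i)\,dt\\
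&\ge\langle y_i\rangle_{p_i}+c\sum_{z,z'}p_i(z)p_i(z')\{y_i(z)-y_i(z')\}^2 .
\end{align*}
Take the expectation over $X_i$, replace $p_i$ by $p$ at the cost of a constant, and sum over $i$. This gives
\[
\E\max Y\ge\E\langle Y\rangle_p\ge ca\,\E\Big\{1-\sum_zp(z)^2\Big\}.
\]
If $\max p\le0.9$ with probability at least $1/2$, we are done. Otherwise, with probability at least $1/2$, the entropy of $p$ satisfies $\mathrm{Ent}(p)\le0.33+0.1\log N\le0.6\log N$. Now
\[
\langle Y\rangle_p=\{\log N-\mathrm{Ent}(p)\}+\log\Big(N^{-1}\sum_ze^{Y(z)}\Big).
\]
The first term is nonnegative, and the second has nonnegative mean by Jensen's inequality. Hence $\E\max Y\ge0.2\log N$.
\end{proof}

The last lemma is the usual moment matching argument, as in \cite{GV,MWY}.

\begin{lemma}\label{moments}
Let the probability measure $G$ be carried by a compact subset $S$ of a ball of radius $b$. Let $k$ be the dimension of the space of polynomials of degree at most $m$ restricted to $S$. Then some $g\in\M_k$ satisfies
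\[
\int|g-f_G|\le2\Big(\sum_{p>m}b^{2p}/p!\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Center the ball at the origin. By Carath\'eodory's theorem there is $G'$ on $S$ with at most $k$ atoms and the same moments as $G$ up to degree $m$. Expand $\phi_d(\cdot-\theta)/\phi_d$ in Hermite polynomials. The part of degree $p$ is a polynomial of degree $p$ in $\theta$, and its squared $L^2(\phi_d)$ norm is $|\theta|^{2p}/p!$. The parts with $p\le m$ cancel in $(f_G-f_{G'})/\phi_d$. Finally, the $L^1(\phi_d)$ norm is at most the $L^2(\phi_d)$ norm.
\end{proof}

\end{document}
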